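\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ol}{\overline}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Mon}{\operatorname{Mon}}
\newcommand{\Fr}{\operatorname{Fr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

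\title{Hilbert irreducibility for all iterates of a rational map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be any rational map of degree at least two over a number field $K$. We show that for almost all $a\in\bP^1(K)$, and for almost all integers $a$ of $K$, the fibres $f^{-n}(a)$ are irreducible for all $n$ simultaneously. More generally, the conclusion of Hilbert's irreducibility theorem for a given cover holds at every point of the backward orbit of almost every $a$. This solves a problem of K\"onig, Neftin and Rosenberg on arboreal Galois groups. We also show that almost all monic integer polynomials of a given degree have all their iterates irreducible, which was known in degree two.
\end{abstract}


\maketitle

\section{Introduction}

Let $K$ be a number field of degree $s$, let $f\in K(x)$ have degree $d\geq 2$, and write $f^n$ for its $n$-th iterate. For $a\in\bP^1(K)$, the pair $(f,a)$ is called \emph{stable} if for every $n\geq 1$ the set $f^{-n}(a)$ consists of $d^n$ points which are conjugate over $K$. When $f$ is a polynomial and $a \in K$, this means that all of the polynomials $f^n(x)-a$ are irreducible. Hilbert's irreducibility theorem supplies the condition for any one value of $n$ and almost all $a$, but it gives no control over infinitely many $n$ at once. Our main result, Theorem \ref{MT}, implies that $(f,a)$ is stable for almost all $a$, with no hypothesis on $f$. \\

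The study of stability goes back to Odoni \cite{Odo}, who observed that the iterates of an Eisenstein polynomial are again Eisenstein. He also proved that in characteristic zero the $n$-th iterate of the generic monic polynomial of degree $d$ has as its Galois group the iterated wreath product $[S_d]^n$. Danielson and Fein \cite{DF} dealt with binomials. For quadratic polynomials there is a criterion for stability in terms of squares in the critical orbit, see \cite{AM,Jon,DHJ}, and Ahmadi, Luca, Ostafe and Shparlinski \cite{ALOS} showed that almost all monic quadratic polynomials over $\bZ$ have all their iterates irreducible. \\

Eisenstein's criterion requires a fixed point which is totally ramified modulo some prime. For instance, applied at infinity it shows that $(f,a)$ is stable when $f$ is a polynomial and $a$ has valuation $-1$ at a prime of good reduction. In general it says nothing about polynomials at integral $a$, or about other rational maps. Jones and Levy \cite{JL} conjectured that for every non-periodic $a$ the pair $(f,a)$ is \emph{eventually stable}, meaning that the number of irreducible factors of the numerator of $f^n(x)-a$ is bounded. They proved this for maps with good and purely inseparable reduction at some prime. Tucker and Zhu \cite{TZ} recently pointed out that some base points have to be excluded, since the conjecture fails for $(x^6,-1)$. For a polynomial over $\bQ$ outside some explicit families, K\"onig \cite{Kon} has shown that for each fixed $n\geq 2$ only finitely many integers $a$ first lose irreducibility at the $n$-th iterate. That result is not uniform in $n$. \\

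Benedetto, Ghioca, Juul and Tucker \cite{BGJT} were able to treat all $n$ together when $f$ is post-critically finite and its monodromy group is a $p$-group. In that case a Frattini argument reduces the whole tower to one finite level. In general the Hilbertian property of the ground field does not control such towers, as Dittmann and Kadets \cite{DK} showed. As far as we are aware, it was not known that an arbitrary rational map over $K$ has even one stable base point in $\bP^1(K)$. \\

By a \emph{cover} we mean a finite morphism $\pi:Y\to\bP^1_K$, where $Y$ is a smooth projective curve which is irreducible over $K$, though not necessarily over $\ol K$. We call $\pi$ \emph{inert} at $\alpha\in\bP^1(\ol K)$ if $\pi^{-1}(\alpha)$ consists of $\deg\pi$ points which are conjugate over $K(\alpha)$. Let $H_K$ be the multiplicative height relative to $K$, and for $a\in\cO_K$ let $\lVert a\rVert$ be the largest absolute value of a conjugate of $a$. Put
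\begin{equation}\label{exc}
\cE_{f,\pi}=\{a\in\bP^1(K): f^n\circ\pi \text{ is not inert at } a \text{ for some } n\geq 0\}
\end{equation}
and
\begin{align*}
N(B)&=\#\{a\in\cE_{f,\pi}:H_K(a)\leq B\},\\
N^\ast(B)&=\#\{a\in\cE_{f,\pi}\cap\cO_K:\lVert a\rVert\leq B\}.
\end{align*}
The total numbers of points in these two ranges are of order $B^2$, by Schanuel's theorem \cite{Sch}, and of order $B^s$.

\begin{theorem}\label{MT}
Let $f\in K(x)$ have degree $d\geq 2$ and let $\pi$ be a cover. Then there exists $\delta=\delta(K,f,\pi)>0$ such that for $B\geq 2$ we have
\begin{equation}\label{MT bd}
N(B)=O_{K,f,\pi}\left(\frac{B^2}{(\log B)^{\delta}}\right),\qquad
N^\ast(B)=O_{K,f,\pi}\left(\frac{B^s}{(\log B)^{\delta}}\right).
\end{equation}
\end{theorem}

A point $a$ lies outside $\cE_{f,\pi}$ exactly when $(f,a)$ is stable and $\pi$ is inert at every point of the backward orbit $\bigcup_{n\geq0}f^{-n}(a)$. In particular, for every $f$ the conjecture of Jones and Levy holds at a set of base points of density one. The same follows for Sookdeo's conjecture, which asserts that the backward orbit of $a$ contains only finitely many points that are integral, outside a given finite set of places, relative to a given non-preperiodic point of $\bP^1(K)$. Indeed, Sookdeo \cite{Soo} proved this for eventually stable pairs; see \cite[Theorem 3.1]{JL}. \\

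The freedom to choose $\pi$ gives information about the arboreal Galois groups $G_n(f,a)=\Gal(K(f^{-n}(a))/K)$. Let $\Mon(f^n)$ be the Galois group of $f^n(x)-t$ over $K(t)$. Suppose that $\Gamma=\Mon(f)$ is almost simple, with non-abelian simple socle $S$. The kernels of $\Mon(f^n)\to\Mon(f^{n-1})$ and of $G_n(f,a)\to G_{n-1}(f,a)$ are subgroups of $\Gamma^{d^{n-1}}$, and such a kernel is called \emph{large} if it contains $S^{d^{n-1}}$. K\"onig, Neftin and Rosenberg \cite{KNR} proved that the kernels of the first kind are large for a wide class of polynomials over $\bQ$. They left open \cite[\S1]{KNR} whether there must then be infinitely many $a\in\bQ$ for which the kernels of the second kind are large, even just for infinitely many $n$. We obtain this for almost all $a$ and all $n$.

\begin{theorem}\label{large}
Let $f\in K(x)$ have degree $d$. Suppose that $\Mon(f)$ is primitive and almost simple, and that the kernel of $\Mon(f^2)\to\Mon(f)$ is large. Then there is a set $\cE\subset\bP^1(K)$, whose counting functions satisfy \eqref{MT bd}, such that for $a\notin\cE$ the pair $(f,a)$ is stable and the kernel of $G_n(f,a)\to G_{n-1}(f,a)$ is large for every $n\geq1$.

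The hypotheses hold when $K=\bQ$ and $f$ is an indecomposable polynomial of degree $d\geq5$ which is not linearly related over $\bC$ to $x^d$ or to a Chebyshev polynomial. In that case, for every $a\in\bQ\setminus\cE$ and every $a_0\in\bQ$ whose forward orbit avoids $a$, the primes $p$ such that $f^n(a_0)\equiv a \pmod p$ for some $n$ have density zero.
\end{theorem}

We can also fix the base point and let the polynomial vary. This extends the result of \cite{ALOS} mentioned above to every degree.

\begin{theorem}\label{poly}
Let $d\geq2$ and $m\geq1$. There exists $\delta>0$ such that all but $O_{d,m}(B^d(\log B)^{-\delta})$ of the monic polynomials $f\in\bZ[x]$ of degree $d$ with coefficients in $[-B,B]$ have the following property. For every $n\geq0$ the polynomial $f^n$ is irreducible over $\bQ$, and for every root $\alpha$ of $f^n$ the Galois group of $f^m(x)-\alpha$ over $\bQ(\alpha)$ is $[S_d]^m$.

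If $d\geq5$ and $m\geq 2$, then for each $f$ with this property and each $a_0\in\bZ$ whose forward orbit avoids $0$, the primes dividing some $f^n(a_0)$ have density zero.
\end{theorem}

Hilbert's theorem, applied to a single iterate, only makes the densities in the last two theorems smaller than a prescribed $\varepsilon>0$; see \cite{Odo} and \cite[Corollary 1.3]{KNR}. The exponents $\delta$ that we obtain are very small, and we do not know whether $\cE_{f,\pi}$ is a thin set. \\

The idea of the proof is as follows. Once $f^{-n}(a)$ is known to be a single Galois orbit, a Frobenius element found at any one of its points is available at all of them. If $w$ is an algebraic point and $a\equiv f^n(w)$ modulo a suitable prime, then $f^{-n}(a)$ contains a point congruent to $w$, which has the same Frobenius class as $w$. When $w$ is preperiodic, the points $f^n(w)$ take only finitely many values, so that finitely many congruences on $a$ deal with all $n$. The use of Frobenius classes at several primes to prove Hilbert's theorem is due to Fried \cite{Fri} and Ekedahl \cite{Eke}. Zannier \cite{Zan} used reduction modulo primes to carry irreducibility from torsion points of algebraic groups to other points, and our preperiodic points play a similar part. \\

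In \S\ref{Prelim} we split $N(B)$ into two terms and dispose of the one which comes from small $n$. In \S\ref{Preper} we construct preperiodic points with prescribed Frobenius class for an arbitrary map $f$, which is the main step. The large sieve then gives Theorem \ref{MT} in \S\ref{N2}. Theorems \ref{large} and \ref{poly} are proved in \S\ref{Kernels} and \S\ref{Family}.

\section{Preliminaries}
\label{Prelim}

A composite $\pi_1\circ\pi_2$ is inert at $a$ if and only if $\pi_1$ is inert at $a$ and $\pi_2$ is inert at the points of $\pi_1^{-1}(a)$. Hence $\cE_{f,\pi}$ can only grow when $\pi$ is replaced by a cover $\pi\circ\pi'$. Passing to a Galois extension of $K(t)$ which contains the function fields of both $\pi$ and $f$, we assume until the end of \S\ref{N2} that
\begin{equation}\label{galois}
\pi \text{ is Galois with group } G, \text{ and } \pi=f\circ\pi_0 \text{ for some cover } \pi_0.
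\end{equation}
Let $U\subset\bA^1_K$ be the complement of the branch points of $\pi$. Fix a positive integer $\Delta$, divisible by $6$, by $d!$ and by the discriminant of $K$, such that $f$ has good reduction at the primes not dividing $\Delta$, and such that $\pi^{-1}(U)\to U$ extends to a finite \'etale $G$-torsor over an open subscheme $\cU$ of the affine line over $\cO_K[1/\Delta]$. A bar over a point or a map will denote reduction modulo the prime under discussion. \\

We recall some standard facts about a finite \'etale $G$-torsor $\cT\to\cV$. For a perfect field $F$, the fibre over a point $x\in\cV(F)$ determines a homomorphism from the absolute Galois group of $F$ to $G$, up to conjugacy. We write $D(x,F)$ for its image. If $F$ is finite, we write $\Fr(x,F)$ for the conjugacy class of the image of the Frobenius automorphism. Enlarging $F$ replaces $D(x,F)$ by a subgroup. If $F$ is a $p$-adic field with residue field $\kappa$ and $x\in\cV(\cO_F)$, then $D(x,F)$ is generated by an element of $\Fr(\bar x,\kappa)$. Consequently, if $E$ is a number field, $x\in\cV(E)$, and $E$ is embedded in such a field $F$, then
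\begin{equation}\label{special}
x\in\cV(\cO_F)\implies D(x,E)\cap\Fr(\bar x,\kappa)\neq\emptyset.
\end{equation}

For $\alpha\in U(\ol K)$ we abbreviate $D(\alpha,K(\alpha))$ to $D(\alpha)$, so that $\pi$ is inert at $\alpha$ exactly when $D(\alpha)=G$. Let $C$ be a conjugacy class of $G$. We say that $a\in\bP^1(K)$ has a \emph{$C$-witness at level $n$} if $D(\alpha)\cap C\neq\emptyset$ for some $\alpha\in f^{-n}(a)\cap U(\ol K)$.

\begin{lemma}\label{induct}
Let $n\geq1$. Suppose that $f^{n-1}\circ\pi$ is inert at $a$, and that $a$ has a $C$-witness at level $n$ for every conjugacy class $C$ of $G$. Then $f^n\circ\pi$ is inert at $a$.
\end{lemma}

\begin{proof}
By \eqref{galois} we have $f^{n-1}\circ\pi=f^n\circ\pi_0$, so $f^n$ is inert at $a$. The points $\alpha\in f^{-n}(a)$ are therefore conjugate over $K$. Thus they all lie in $U$, and the groups $D(\alpha)$ are conjugate in $G$. It follows that each $D(\alpha)$ meets every conjugacy class of $G$. By Jordan's lemma no proper subgroup does so, and hence $D(\alpha)=G$.
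\end{proof}

Let $n_0\geq1$ be an integer, to be chosen in \S\ref{N2} in terms of $f$ and $\pi$. Put
\begin{align*}
\cE_1&=\{a\in\bP^1(K): f^n\circ\pi \text{ is not inert at } a \text{ for some } 0\leq n<n_0\},\\
\cE_2&=\{a\in\bP^1(K): a \text{ has no $C$-witness at level $n$, for some $C$ and } n\geq n_0\}.
\end{align*}
Define $N_i(B)$ and $N_i^\ast(B)$ in the same way as $N(B)$ and $N^\ast(B)$, with $\cE_i$ in place of $\cE_{f,\pi}$. Lemma \ref{induct} and induction on $n$ show that $\cE_{f,\pi}\subset\cE_1\cup\cE_2$, whence
\begin{equation}\label{split}
N(B)\leq N_1(B)+N_2(B),\qquad N^\ast(B)\leq N_1^\ast(B)+N_2^\ast(B).
\end{equation}
The set $\cE_1$ is thin \cite[\S9.2]{Ser}. By the theorem of Cohen and Serre \cite[\S13.1]{Ser}, a thin subset of $\cO_K^{\,e}$ has $O(B^{s(e-1/2)}\log B)$ points whose coordinates have size at most $B$, and a thin subset of $\bP^1(K)$ has $O(B^{3/2}\log B)$ points with $H_K\leq B$. Therefore
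\begin{equation}\label{N1 bd}
N_1(B)=O(B^{3/2}\log B),\qquad N_1^\ast(B)=O(B^{s/2}\log B),
\end{equation}
and it remains to estimate $N_2(B)$ and $N_2^\ast(B)$. \\

We shall use two standard tools. The first is the twisting argument behind the function field form of Chebotarev's theorem; compare \cite{Eke}.

\begin{lemma}\label{twist}
Let $E$ be a number field, let $\cV$ be a scheme of finite type over $\cO_E$, and let $\cT\to\cV$ be a finite \'etale $G$-torsor. Let $x_0\in\cV(E)$ be a point at which $\cV_E$ is smooth of dimension $e$. Then for all but finitely many primes of $E$, with residue field $\bF_q$ say, and for every positive integer $\ell\equiv1\pmod{|G|}$, we have
\[
\#\{x\in\cV(\bF_{q^\ell}):\Fr(x,\bF_{q^\ell})=\Fr(\bar x_0,\bF_q)\}\geq\frac{q^{\ell e}}{2|G|}.
\]
\end{lemma}

\begin{proof}
After removing finitely many primes from the base, $x_0$ extends to a section of $\cV$. Let $\cT_0$ be the pull-back of $\cT$ along this section. Let $\cW\to\cV$ be the scheme of isomorphisms of $G$-torsors from $\cT_0\times\cV$ to $\cT$, which is finite \'etale of degree $|G|$. The identity of $\cT_0$ gives an $E$-rational point of $\cW$ above $x_0$, at which $\cW_E$ is smooth of dimension $e$. This point therefore has a geometrically irreducible affine neighbourhood of dimension $e$. The neighbourhood extends to an open subscheme $\cW_0$ of $\cW$, and all but finitely many fibres of $\cW_0$ are geometrically irreducible of dimension $e$. The Lang--Weil estimate \cite{LW} gives
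\[\#\cW_0(\bF_{q^\ell})=q^{\ell e}+O(q^{\ell(e-1/2)})\geq q^{\ell e}/2\]
for all large $q$, uniformly in $\ell$. If $x\in\cV(\bF_{q^\ell})$ lies below one of these points, then the fibre of $\cT$ at $x$ is isomorphic to $\cT_0\otimes\bF_{q^\ell}$. Thus for $\sigma\in\Fr(\bar x_0,\bF_q)$, the class $\Fr(x,\bF_{q^\ell})$ contains $\sigma^\ell=\sigma$. Each $x$ arises at most $|G|$ times, and the lemma follows.
\end{proof}

The second is an upper bound sieve of small positive dimension.

\begin{lemma}\label{sieve}
Let $e\geq1$ and $0<c\leq1$, and let $\cP$ be a set of primes of lower density $\eta>0$. For $p\in\cP$ let $\Omega_p\subset(\bZ/p\bZ)^e$ have at least $cp^{e-1}$ elements. Then for $X\geq2$ we have
\[
\#\{\mathbf{x}\in\bZ^e\cap[-X,X]^e:\mathbf{x}\bmod p\notin\Omega_p\text{ for all }p\in\cP\}
=O_{e,c,\cP}\left(\frac{X^e}{(\log X)^{c\eta/2}}\right).
\]
\end{lemma}

\begin{proof}
Put $\omega_p=p^{-e}\#\Omega_p$ for $p\in\cP$, and $\omega_p=0$ otherwise. We may assume that $X$ is large and that every $\omega_p<1$. With $Q=X^{1/2}$, the large sieve \cite[\S12.1]{Ser} bounds the left hand side by $O_e(X^e/L)$, where
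\[L=\sum_{b\leq Q}\mu^2(b)\prod_{p\mid b}\frac{\omega_p}{1-\omega_p}.\]
Let $P$ be the product of the primes $p\in\cP$ with $p\leq Q^{1/4}$. For $b\mid P$ put $\gamma(b)=\prod_{p\mid b}(c/p)$, and let $L_0=\sum_{b\mid P}\gamma(b)$. Then
\[
\sum_{b\mid P}\gamma(b)\log b=L_0\sum_{p\mid P}\frac{\gamma(p)\log p}{1+\gamma(p)}\leq L_0\left(\frac{\log Q}{4}+O(1)\right).
\]
The divisors $b>Q$ therefore contribute at most half of $L_0$. Hence
\[L\geq\frac{L_0}{2}=\frac12\prod_{p\mid P}\left(1+\frac cp\right)\gg(\log X)^{c\eta/2}.\qedhere\]
\end{proof}

\section{Preperiodic points with a prescribed Frobenius class}
\label{Preper}

The aim of this section is the following result.

\begin{proposition}\label{key}
Let $C$ be a conjugacy class of $G$. Then there exist $w\in U(\ol K)$ and integers $r\geq0$, $k\geq1$ such that
\begin{itemize}
\item[(a)] the forward orbit $\{f^n(w):n\geq0\}$ contains neither $\infty$ nor a critical point of $f$,
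\item[(b)] the point $z=f^r(w)$ satisfies $f^k(z)=z$ and $(f^k)'(z)\neq1$, and
\item[(c)] $D(w)\cap C\neq\emptyset$.
\end{itemize}
\end{proposition}

Over a finite field every point is preperiodic, and Lemma \ref{twist} provides many points with Frobenius class $C$. We have to lift one of them to a preperiodic point in characteristic zero. The lift must not enlarge the residue field, since that would replace the Frobenius element by one of its powers. Hensel's lemma suffices unless the reduced orbit meets a critical point or ends in a cycle of multiplier $1$. We shall avoid the first possibility by the choice of the finite field. For the second we allow the period to be multiplied by $p$, as in the next lemma. The quotient $h$ which appears in its proof is a device from Lubin's work on $p$-adic dynamical systems \cite{Lub1,Lub2}.

\begin{lemma}\label{lift}
Let $p\geq5$, and let $F$ be a finite unramified extension of $\bQ_p$ with ring of integers $\cO$. Let $g\in\cO[[x]]$ satisfy $g(0)\in p\cO$, and suppose that the $p$-th iterate $g^p(x)$ is not congruent to $x$ modulo $p$. Then there exist a finite totally ramified extension $F'/F$, possibly trivial, an element $\xi$ of the maximal ideal of $\cO_{F'}$, and $t\in\{1,p\}$, such that $g^t(\xi)=\xi$ and $(g^t)'(\xi)\neq1$.
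\end{lemma}

\begin{proof}
Write $g(x)=c_0+\lambda x+c_2x^2+\cdots$. Since $c_0\in p\cO$, all the substitutions below converge in $\cO[[x]]$. If $\lambda\not\equiv1\pmod p$, then by Hensel's lemma $g$ has a fixed point $\xi\in p\cO$, and $g'(\xi)\equiv\lambda \pmod p$. We may then take $F'=F$ and $t=1$.

Suppose that $\lambda\equiv1\pmod p$. Define $\Psi\in\cO[[x,y]]$ by $g(x)-g(y)=(x-y)\Psi(x,y)$. Summing the differences $g^{i+1}(x)-g^i(x)$ over $0\leq i<p$, we find that
\begin{equation}\label{h def}
g^p(x)-x=(g(x)-x)\,h(x),\qquad h(x)=\sum_{i=0}^{p-1}\prod_{j=0}^{i-1}\Psi\big(g^{j+1}(x),g^j(x)\big).
\end{equation}
By hypothesis $h\not\equiv0\pmod p$. We compute $h(0)$ modulo $p^2$. Induction on $j$ gives $g^j(0)\equiv jc_0\pmod{p^2}$. As $\Psi(x,y)=\lambda+c_2(x+y)$ up to terms of degree at least two, it follows that
\[\Psi\big(g^{j+1}(0),g^j(0)\big)\equiv1+(\lambda-1)+(2j+1)c_2c_0\pmod{p^2}.\]
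Both $\lambda-1$ and $c_0$ are divisible by $p$, so
\[h(0)\equiv\sum_{i=0}^{p-1}\big(1+i(\lambda-1)+i^2c_2c_0\big)\equiv p\pmod{p^2}.\]
In the last step we used that $\sum_{i<p} i$ and $\sum_{i<p} i^2$ are multiples of $p$ when $p\geq5$.

By the Weierstrass preparation theorem, $h$ is the product of a unit of $\cO[[x]]$ and a distinguished polynomial. The constant term of this polynomial is a uniformizer of $F$, so it is an Eisenstein polynomial of positive degree. Let $\xi$ be one of its roots and put $F'=F(\xi)$. Then $F'/F$ is totally ramified, $\xi$ lies in the maximal ideal, and $\xi$ is a simple zero of $h$.

If $g(\xi)\neq\xi$, then \eqref{h def} shows that $\xi$ is a simple zero of $g^p(x)-x$, and we take $t=p$. If $g(\xi)=\xi$, then $0=h(\xi)=\sum_{i<p}g'(\xi)^i$. Hence $g'(\xi)\neq1$, and we take $t=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Hilbert's irreducibility theorem there exists $b\in U(K)$ with $D(b)=G$. By Chebotarev's theorem there are infinitely many primes of $K$ at which $\bar b$ has Frobenius class $C$. Fix one such prime $\fp\nmid\Delta$ for which the conclusion of Lemma \ref{twist} holds with $\cV=\cU$ and $x_0=b$. Let $\bF_q$ be its residue field and $p$ its residue characteristic. Choose a prime number $\ell\equiv1\pmod{|G|}$ with $\ell>2d$ and $q^\ell>2|G|q$. Lemma \ref{twist} then gives a point
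\begin{equation}\label{w bar}
\bar w\in\cU(\bF_{q^\ell}),\qquad \bar w\notin\bF_q,\qquad \Fr(\bar w,\bF_{q^\ell})=C.
\end{equation}

We claim that
\begin{equation}\label{degree}
u\in\bF_{q^\ell}\setminus\bF_q\implies \bar f(u)\in\bF_{q^\ell}\setminus\bF_q \ \text{ and }\ \bar f'(u)\neq0.
\end{equation}
Since $\ell$ is prime, such an element $u$ has degree $\ell$ over $\bF_q$. If $\bar f(u)$ were in $\bP^1(\bF_q)$, then $u$ would have degree at most $d<\ell$. Next, write $\bar f=P_1/P_2$ in lowest terms. This map is separable because $p>d$, so $P_1'P_2-P_1P_2'$ is a non-zero polynomial over $\bF_q$. Its degree is less than $2d$, so it does not vanish at $u$. This proves \eqref{degree}. Thus the forward orbit of $\bar w$ contains neither $\infty$ nor a critical point of $\bar f$. The orbit is finite, so there exist $r\geq0$ and $k_0\geq1$ such that $\bar z=\bar f^r(\bar w)$ is fixed by $\bar f^{k_0}$.

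Let $F$ be the unramified extension of $K_\fp$ of degree $\ell$. By the choice of $\Delta$, we have $p\geq5$ and $F$ is unramified over $\bQ_p$. Choose a lift $z_0\in\cO_F$ of $\bar z$. Since $f^{k_0}$ has good reduction and $\bar z$ is not a pole of $\bar f^{k_0}$, the Taylor series
\[g(x)=f^{k_0}(z_0+x)-z_0\]
lies in $\cO_F[[x]]$, and $g(0)\in p\cO_F$. Also $g^p(x)\not\equiv x\pmod p$, because $\bar f^{pk_0}$ has degree greater than one. Let $F'$, $\xi$ and $t$ be as in Lemma \ref{lift}, and put $z=z_0+\xi$ and $k=tk_0$. Then $f^k(z)=z$ and $(f^k)'(z)\neq1$.

By \eqref{degree} and the chain rule, $\bar w$ is a simple solution of $\bar f^r(x)=\bar z$. Hensel's lemma therefore gives $w\in\cO_{F'}$ which reduces to $\bar w$ and satisfies $f^r(w)=z$. Being preperiodic, $w$ is algebraic over $K$, and we have established (b). Statement (a) holds because it holds after reduction. Finally, $w\in\cU(\cO_{F'})$ since $\cU$ is open and contains $\bar w$. The field $K(w)$ is embedded in $F'$, and the residue field of $F'$ is still $\bF_{q^\ell}$. Hence (c) follows from \eqref{special} and \eqref{w bar}.
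\end{proof}

\section{Bounding $N_2(B)$: end of the proof of Theorem \ref{MT}}
\label{N2}

For each conjugacy class of $G$ we choose $w$, $r$ and $k$ as in Proposition \ref{key}, and we take $n_0$ to be larger than all of the integers $r$ so obtained. \\

Fix a class $C$, with its data $w,r,k$, and put $E=K(w)$. Consider the primes $\fP\nmid\Delta$ of $E$ such that
\begin{itemize}
\item[(i)] the residue field of $\fP$ is a prime field $\bF_p$,
\item[(ii)] every point $u$ in the forward orbit of $w$ is integral at $\fP$ and satisfies $\bar f'(\bar u)\neq0$, and
\item[(iii)] $\bar w\in\cU(\bF_p)$ and $\Fr(\bar w,\bF_p)=C$.
\end{itemize}
Condition (i) holds for a set of primes of density one. Condition (ii) excludes only finitely many primes, by Proposition \ref{key}(a) and the finiteness of the orbit. By Proposition \ref{key}(c) and Chebotarev's theorem, $\bar w$ has Frobenius class $C$ for a set of primes of positive density. At most $[E:\bQ]$ primes of $E$ lie above a given rational prime, so the set $\cP$ of rational primes lying below a prime with the properties (i)--(iii) has positive lower density. For each $p\in\cP$ fix such a prime $\fP_p$, and let $\fp_p$ be the prime of $K$ below it. Both have residue field $\bF_p$.

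\begin{lemma}\label{witness}
Let $p\in\cP$, $n\geq0$ and $a\in\bP^1(K)$. If $a\equiv f^n(w)\pmod{\fP_p}$, then $a$ has a $C$-witness at level $n$.
\end{lemma}

\begin{proof}
By (ii) and the chain rule, $\bar w\in\bF_p$ is a simple solution of $\bar f^n(x)=\bar a$. By Hensel's lemma there is an integer $\alpha$ of the completion $K_{\fp_p}$ with $f^n(\alpha)=a$ and $\bar\alpha=\bar w$. This $\alpha$ is algebraic over $K$, and by (iii) it is an integral point of $\cU$. Now \eqref{special} and (iii) show that $D(\alpha)$ meets $C$.
\end{proof}

For $n\geq n_0$ the point $f^n(w)$ lies in the cycle $Z=\{f^{r+j}(w):0\leq j<k\}$. For $\zeta\in Z$ put
\[\cA(\zeta)=\{a\in\bP^1(K):a\not\equiv\zeta\ (\mathrm{mod}\ \fP_p)\text{ for all }p\in\cP\}.\]
By Lemma \ref{witness}, a point which lacks a $C$-witness at some level $n\geq n_0$ lies in one of the sets $\cA(\zeta)$. Letting $C$ vary, we see that $\cE_2$ is covered by finitely many sets of this form. It therefore suffices to count the points in one of them. \\

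Identify $\cO_K$ with $\bZ^s$ by means of an integral basis. An integer with $\lVert a\rVert\leq B$ then has coordinates $O(B)$. Let $\Omega_p$ be the set of classes in $\cO_K/p\cO_K$ which reduce modulo $\fp_p$ to $\bar\zeta\in\bF_p$. It has $p^{s-1}$ elements. Lemma \ref{sieve} gives, for some $\delta>0$,
\[\#\{a\in\cA(\zeta)\cap\cO_K:\lVert a\rVert\leq B\}=O\left(B^s(\log B)^{-\delta}\right).\]

Every $a\in\bP^1(K)$ with $H_K(a)\leq B$ can be written as $(x:y)$, where $x,y\in\cO_K$ and $\lVert x\rVert,\lVert y\rVert=O_K(B^{1/s})$; see \cite[\S13.4]{Ser}. This time let $\Omega_p$ consist of the pairs $(x,y)\in(\cO_K/p\cO_K)^2$ whose reductions modulo $\fp_p$ satisfy $\bar y\neq0$ and $\bar x=\bar\zeta\bar y$. It has $(p-1)p^{2s-2}\geq p^{2s-1}/2$ elements, and it is avoided by every pair which represents a point of $\cA(\zeta)$. Applying Lemma \ref{sieve} with $e=2s$ and $X\asymp B^{1/s}$, and decreasing $\delta$ if necessary, we obtain
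\[\#\{a\in\cA(\zeta):H_K(a)\leq B\}=O\left(B^2(\log B)^{-\delta}\right).\]

Summing over $\zeta$ and $C$, we conclude that for some $\delta>0$ we have
\[N_2(B)=O\left(B^2(\log B)^{-\delta}\right),\qquad N_2^\ast(B)=O\left(B^s(\log B)^{-\delta}\right).\]
Together with \eqref{split} and \eqref{N1 bd}, this proves Theorem \ref{MT}. \qed

\section{Large kernels: the proof of Theorem \ref{large}}
\label{Kernels}

Theorem \ref{MT} controls the Galois action to a fixed depth below every vertex of the tree of preimages. We show that in the almost simple case depth two is enough. The comparison of kernels in the second half of the proof is the usual way of excluding diagonal subgroups; compare \cite[\S3]{KNR}. \\

Let a group act on the regular rooted $d$-ary tree, transitively on each level $T_n$, and let $G_n$ be the permutation group induced on $T_n$. For a vertex $v$, let $\Gamma_v$ and $\Lambda_v$ be the groups induced by the stabilizer of $v$ on the children and on the grandchildren of $v$ respectively.

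\begin{lemma}\label{group}
Suppose that each $\Gamma_v$ is almost simple with transitive socle $S_v$, and that for each vertex $u$ the group $\Lambda_u$ contains $\prod_v S_v$, where $v$ runs over the children of $u$. Then $G_n$ contains $\prod_{v\in T_{n-1}}S_v$ for every $n\geq1$.
\end{lemma}

\begin{proof}
The case $n=1$ is clear. Suppose that $G_n$ contains $R=\prod_{u\in T_{n-1}}S_u$, which is then a normal subgroup. Let $J$ be the kernel of $G_{n+1}\to G_n$, and let $M$ be the inverse image of $R$ in $G_{n+1}$.

Fix $u\in T_{n-1}$. Both $J$ and $M$ fix $u$, and their images $J_u$ and $M_u$ in $\Lambda_u$ are normal subgroups. Let $A$ be the product of the groups $S_v$ over the children $v$ of $u$, which is also normal in $\Lambda_u$. We first show that
\begin{equation}\label{siblings}
A\subset J_u.
\end{equation}
Since $S_u$ is transitive, $M_u$ permutes the $d$ simple factors of $A$ transitively. Thus $A$ is a minimal normal subgroup of $\Lambda_u$, and $[M_u,A]\neq1$. As $[M_u,A]\subset M_u\cap A$, we obtain $A\subset M_u$. If \eqref{siblings} fails, then $A\cap J_u=1$, and $A$ embeds as a normal subgroup of $M_u/J_u$. The latter group is a quotient of $M/J\cong R$, so it is a direct product of non-abelian simple groups. In such a product every normal subgroup is a product of some of the factors, and so each simple factor of a normal subgroup is itself normal. This contradicts the fact that $M_u$ moves the factors of $A$, and \eqref{siblings} follows.

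For $v\in T_n$ let $J(v)$ be the kernel of $J\to\Gamma_v$. By \eqref{siblings}, the image of $J$ in $\Gamma_v$ contains $S_v$, and $J(v)\neq J(v')$ whenever $v$ and $v'$ are distinct children of the same vertex. Suppose that $J(v)=J(v')$, where $v$ and $v'$ have different parents, and let $u$ be the parent of $v$. Choose $\sigma\in M$ whose image in $R$ lies in $S_u$ and moves $v$. Then $\sigma$ fixes $v'$, and so
\[J(\sigma v)=\sigma J(v)\sigma^{-1}=\sigma J(v')\sigma^{-1}=J(v')=J(v).\]
This is impossible, since $v$ and $\sigma v$ are distinct children of $u$. Hence the groups $J(v)$ are pairwise distinct. They are conjugate in $G_{n+1}$, so none of them contains another.

Now fix $v\in T_n$. For $v'\neq v$, the image of $J(v')$ in $\Gamma_v$ is non-trivial and is normalized by $S_v$. It therefore contains $S_v$, because $S_v$ is simple and has trivial centralizer in $\Gamma_v$. If two normal subgroups $X_1,X_2$ of $J$ have images containing $S_v$, then so does $X_1\cap X_2$, since it contains $[X_1,X_2]$ and $S_v$ is perfect. Hence the image of $\bigcap_{v'\neq v}J(v')$ contains $S_v$. This intersection moves only the children of $v$, so $S_v\subset G_{n+1}$. This completes the induction.
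\end{proof}

To prove Theorem \ref{large}, let $\pi$ be the Galois closure of the cover $f^2$, and put $\cE=\cE_{f,\pi}$. This set satisfies \eqref{MT bd} by Theorem \ref{MT}. Let $a\notin\cE$. Then $(f,a)$ is stable, so the sets $T_n=f^{-n}(a)$ form a regular rooted $d$-ary tree, and $\Gal(\ol K/K)$ acts transitively on each level. At every vertex $v$ the cover $\pi$ is inert. Therefore $\Lambda_v$ is $\Mon(f^2)$, with its natural action on a tree of depth two, and $\Gamma_v$ is $\Mon(f)$. The socle of $\Mon(f)$ is transitive since that group is primitive, and the kernel of $\Mon(f^2)\to\Mon(f)$ is large by assumption. Lemma \ref{group} now gives the first assertion of the theorem. \\

For the second we quote two results from \cite{KNR}. Let $f\in\bQ[x]$ be indecomposable of degree $d\geq5$, and not linearly related over $\bC$ to $x^d$ or to a Chebyshev polynomial. Then $\Mon(f)$ is primitive and almost simple, and the kernels of $\Mon(f^n)\to\Mon(f^{n-1})$ are large; see \cite[Theorem 1.1]{KNR} and the generalization stated directly after it. Thus $f$ satisfies our hypotheses. The statement about primes then follows from the next lemma, which is \cite[Theorem 1.4(2)]{KNR}. This completes the proof of Theorem \ref{large}. \qed

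\begin{lemma}[K\"onig--Neftin--Rosenberg]\label{KNR lem}
Let $f$ be as in the preceding paragraph, and let $a\in\bQ$ not be a branch point of any iterate of $f$. Suppose that $(f,a)$ is eventually stable, and that the kernel of $G_n(f,a)\to G_{n-1}(f,a)$ is large for infinitely many $n$. Then for every $a_0\in\bQ$ whose forward orbit avoids $a$, the primes $p$ such that $f^n(a_0)\equiv a\pmod p$ for some $n$ have density zero.
\end{lemma}

\section{Varying the polynomial: the proof of Theorem \ref{poly}}
\label{Family}

The constants in Theorem \ref{MT} depend on $f$, so we cannot simply sum over polynomials. Instead we apply Proposition \ref{key} to a single polynomial and deform the resulting orbit. This is where the condition $(f^k)'(z)\neq1$ is needed. \\

Let $G=[S_d]^m$, the automorphism group of the rooted $d$-ary tree of depth $m$. Let $\cX\subset\bA_\bZ^{d+1}$ be the open subscheme of pairs $(\varphi,y)$, with $\varphi$ a monic polynomial of degree $d$, on which the discriminant of $\varphi^m(x)-y$ is invertible. The isomorphisms from the standard tree to the tree $\bigsqcup_{i\leq m}\varphi^{-i}(y)$ form a finite \'etale $G$-torsor over $\cX$. For this torsor, $D((\varphi,y),F)$ is the Galois group of $\varphi^m(x)-y$ over $F$.

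By Odoni's theorem \cite{Odo}, quoted in the introduction, and Hilbert's irreducibility theorem, there is a monic $f_0\in\bQ[x]$ of degree $d$ such that $f_0^m$ has Galois group $G$. The restriction of our torsor to the line $\varphi=f_0$ is then irreducible, and it defines a cover satisfying \eqref{galois} for the map $f_0$. \\

Let $C$ be a conjugacy class of $G$, and let $w,r,k$ be given by Proposition \ref{key} for $f_0$ and this cover. Put $E=\bQ(w)$. For $0\leq j<k$, let $\cV_j\subset\cX$ be the locally closed subscheme defined by
\begin{equation}\label{Vj}
\varphi^k(0)=0,\qquad\varphi^{r+j}(y)=0,\qquad(\varphi^k)'(0)\neq0,\qquad(\varphi^{r+j})'(y)\neq0.
\end{equation}

\begin{lemma}\label{deform}
There is a set $\cP$ of primes of positive lower density such that for every $p\in\cP$, at least $p^{d-1}/(2|G|)$ points of $\cV_j(\bF_p)$ have Frobenius class $C$.
\end{lemma}

\begin{proof}
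Put $\zeta=f_0^{r+j}(w)$ and $\varphi_\tau(x)=f_0(x+\tau)-\tau$. By Proposition \ref{key}, the point $x_0=(\varphi_\zeta,w-\zeta)$ lies in $\cV_j(E)$. Translation by $\zeta$ identifies its tree of preimages with that of $(f_0,w)$, so $D(x_0,E)$ meets $C$.

We check that the two equations in \eqref{Vj} have independent differentials at $x_0$. The first does not involve $y$, and the second has non-zero derivative with respect to $y$. It is thus enough to see that the first has non-zero differential. Along the curve $\tau\mapsto\varphi_\tau$ we have $\varphi_\tau^k(0)=f_0^k(\tau)-\tau$, whose derivative at $\tau=\zeta$ is $(f_0^k)'(\zeta)-1$. This is non-zero by Proposition \ref{key}(b), since $(f_0^k)'$ takes the same value at all points of the cycle. Hence $\cV_j\otimes E$ is smooth of dimension $d-1$ at $x_0$.

By Chebotarev's theorem, $\bar x_0$ has Frobenius class $C$ for a positive density of the primes of $E$ of residue degree one. The result follows from Lemma \ref{twist} with $\ell=1$.
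\end{proof}

For $p\in\cP$, let $\Omega_p\subset\bF_p^{\,d}$ be the set of polynomials $\varphi$ which occur in the points counted in Lemma \ref{deform}. Each $\varphi$ occurs with at most $d^{r+j}$ values of $y$, so $\#\Omega_p\gg p^{d-1}$. By Lemma \ref{sieve} there exists $\delta>0$ such that all but $O(B^d(\log B)^{-\delta})$ of our polynomials $f$ reduce into $\Omega_p$ for some $p\in\cP$.

Take such $f$ and $p$, and let $(\bar f,y)\in\cV_j(\bF_p)$ have Frobenius class $C$. If $n=r+j+ik$ with $i\geq0$, then \eqref{Vj} gives
\[\bar f^n(y)=0,\qquad(\bar f^n)'(y)=\big((\bar f^k)'(0)\big)^i\,(\bar f^{r+j})'(y)\neq0.\]
So $f^n$ has a root $\alpha\in\bZ_p$ which reduces to $y$. Then $(f,\alpha)\in\cX(\bZ_p)$, and by \eqref{special} the Galois group of $f^m(x)-\alpha$ over $\bQ(\alpha)$ meets $C$. \\

We carry this out for each of the finitely many pairs $(C,j)$, discard the exceptional polynomials, and take $n_0$ larger than all the integers $r$. For each remaining $f$, each $n\geq n_0$ and each $C$, there is a root $\alpha$ of $f^n$ for which the Galois group of $f^m(x)-\alpha$ over $\bQ(\alpha)$ meets $C$. We also discard those $f$ for which the Galois group of $f^{n_0+m}$ is smaller than $[S_d]^{n_0+m}$. By Odoni's theorem these form a thin set, so there are $O(B^{d-1/2}\log B)$ of them.

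For the polynomials that are left, the property in Theorem \ref{poly} holds when $n<n_0$. Suppose that $n\geq n_0$ and that it holds for $n-1$. Then $f^{n-1}$ is irreducible, and $f(x)-\beta$ is irreducible over $\bQ(\beta)$ for each root $\beta$ of $f^{n-1}$. Hence $f^n$ is irreducible, and its roots $\alpha$ are conjugate. As in Lemma \ref{induct}, the Galois group of $f^m(x)-\alpha$ over $\bQ(\alpha)$ then meets every conjugacy class of $G$, so it equals $G$. This proves the first assertion of Theorem \ref{poly}. \\

Finally, let $d\geq5$ and $m\geq2$, and let $f$ have the property just established. Lemma \ref{group} applies to the tree of preimages of $0$, with $\Gamma_v=S_d$ and $\Lambda_v=[S_d]^2$. Thus the kernel of $G_n(f,0)\to G_{n-1}(f,0)$ is large for all $n\geq1$. Since $f$ has Galois group $S_d$, we have $\Mon(f)=S_d$. The geometric monodromy group is a transitive normal subgroup of $S_d$, so it contains $A_d$. Therefore $f$ is indecomposable, and is not linearly related to $x^d$ or to a Chebyshev polynomial. Lemma \ref{KNR lem}, with $a=0$, completes the proof of Theorem \ref{poly}. \qed

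\begin{thebibliography}{99}

\bibitem{ALOS} O.~Ahmadi, F.~Luca, A.~Ostafe, I.~E.~Shparlinski, \emph{On stable quadratic polynomials}, Glasg. Math. J. \textbf{54} (2012), 359--369.

\bibitem{AM} M.~Ayad, D.~L.~McQuillan, \emph{Irreducibility of the iterates of a quadratic polynomial over a field}, Acta Arith. \textbf{93} (2000), 87--97.

\bibitem{BGJT} R.~L.~Benedetto, D.~Ghioca, J.~Juul, T.~J.~Tucker, \emph{Specializations of iterated Galois groups of PCF rational functions}, arXiv:2309.00840.

\bibitem{DF} L.~Danielson, B.~Fein, \emph{On the irreducibility of the iterates of $x^n-b$}, Proc. Amer. Math. Soc. \textbf{130} (2002), 1589--1596.

\bibitem{DHJ} D.~DeMark, W.~Hindes, R.~Jones, M.~Misplon, M.~Stoll, M.~Stoneman, \emph{Eventually stable quadratic polynomials over $\bQ$}, New York J. Math. \textbf{26} (2020), 526--561.

\bibitem{DK} P.~Dittmann, B.~Kadets, \emph{Odoni's conjecture on arboreal Galois representations is false}, arXiv:2012.03076.

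\bibitem{Eke} T.~Ekedahl, \emph{An effective version of Hilbert's irreducibility theorem}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math. \textbf{91}, Birkh\"auser, 1990, 241--249.

\bibitem{Fri} M.~Fried, \emph{On Hilbert's irreducibility theorem}, J. Number Theory \textbf{6} (1974), 211--231.

\bibitem{Jon} R.~Jones, \emph{The density of prime divisors in the arithmetic dynamics of quadratic polynomials}, J. Lond. Math. Soc. (2) \textbf{78} (2008), 523--544.

\bibitem{JL} R.~Jones, A.~Levy, \emph{Eventually stable rational functions}, Int. J. Number Theory \textbf{13} (2017), 2299--2318.

\bibitem{Kon} J.~K\"onig, \emph{Reducible fibers of polynomials over integers: the Hilbert--Siegel problem over $\bQ$ and its applications}, arXiv:2611.02434.

\bibitem{KNR} J.~K\"onig, D.~Neftin, S.~Rosenberg, \emph{Polynomial compositions with large monodromy groups and applications to arithmetic dynamics}, arXiv:2401.17872.

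\bibitem{LW} S.~Lang, A.~Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem{Lub1} J.~Lubin, \emph{Nonarchimedean dynamical systems}, Compositio Math. \textbf{94} (1994), 321--346.

\bibitem{Lub2} J.~Lubin, \emph{Sen's theorem on iteration of power series}, Proc. Amer. Math. Soc. \textbf{123} (1995), 63--66.

\bibitem{Odo} R.~W.~K.~Odoni, \emph{The Galois theory of iterates and composites of polynomials}, Proc. London Math. Soc. (3) \textbf{51} (1985), 385--414.

\bibitem{Sch} S.~Schanuel, \emph{Heights in number fields}, Bull. Soc. Math. France \textbf{107} (1979), 433--449.

\bibitem{Ser} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, Aspects of Mathematics E15, Vieweg, Braunschweig, 1989.

\bibitem{Soo} V.~A.~Sookdeo, \emph{Integer points in backward orbits}, J. Number Theory \textbf{131} (2011), 1229--1239.

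\bibitem{TZ} T.~J.~Tucker, Z.~Zhu, \emph{A counterexample to the eventual stability conjecture}, arXiv:2610.28688.

\bibitem{Zan} U.~Zannier, \emph{Hilbert irreducibility above algebraic groups}, Duke Math. J. \textbf{153} (2010), 397--425.

\end{thebibliography}

\end{document}
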